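\documentclass[12pt]{article}

\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{amsthm}

\newtheorem{prop}{Proposition}
\newtheorem{nt}{Remark}
\newtheorem{Th}{Theorem}
\newtheorem{lemma}{Lemma}

\newcommand{\oo}{{\mathcal O}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\Ztr}{\Z_{\rm tr}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\lrto}{\longrightarrow}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{$K$-groups of division algebras on algebraic surfaces}
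\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
Let $F$ be the function field of a surface over a finite or an algebraically closed field, and let $D$ be a central simple $F$-algebra of any degree prime to the characteristic. We prove that the reduced norm $K_2(D) \to K_2(F)$ is an isomorphism. This follows from a Quillen--Lichtenbaum theorem for $D$: with finite coefficients prime to the characteristic, the map from the $K$-theory of $D$ to its \'etale $K$-theory is bijective in degrees at least $3$ and injective in degree $2$. For a variety of any dimension $d$ we prove that twisting by $D$ does not change the motivic cohomology of the function field in weights at least $d$.
\end{abstract}

\section{Introduction}

In~\cite{Pa} A.N.~Parshin expressed the intersection index on a surface $X$ through integer-valued symbols attached to pairs $x \in C$ of a point and a curve. D.V.~Osipov~\cite{O} realized these symbols as commutators in a central extension of the adelic general linear group, and obtained from this the second Chern number of a vector bundle. On the stable special linear group of the field $F = k(X)$, all such extensions come from the group $K_2(F)$. T.~Chinburg, G.~Pappas and M.J.~Taylor~\cite{CPT} developed adelic second Chern classes for bundles of modules over a group algebra, assuming that this algebra is a product of matrix algebras over fields. Without such an assumption one meets the group $K_2(D)$ of a division algebra $D$ over $F$. The basic question is whether this group is again $K_2(F)$.

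For a central simple algebra $D$ over any field $F$ there are reduced norms $\Nrd: K_j(D) \to K_j(F)$ for $j=1,2$, with kernels $SK_j(D)$. The norm for $j=2$ is due to A.A.~Suslin~\cite{S1}. S.~Wang~\cite{Wa} proved that $SK_1(D)=0$ over number fields, and over any field when the index of $D$ is square-free. Suslin~\cite{S2} conjectured the same for fields of cohomological dimension~$3$; see~\cite{Bh} for the case of $p$-adic curves. B.~Kahn and M.~Levine~\cite{KL} proved that $SK_2(D)=0$ when the index is square-free and prime to the characteristic, extending results of A.S.~Merkurjev and M.~Rost on quaternion algebras. Recently H.~Matsukawa~\cite{Ma} studied algebras of arbitrary index over global and higher local fields. He proved, among other things, that $SK_2(D)=0$ over local fields of dimension at most two. His Conjecture~5.3.5 predicts the same over global fields of dimensions two and three.

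In this paper we treat algebras of arbitrary degree prime to the characteristic over the function field $F$ of a surface, where the ground field $k$ is finite or algebraically closed. We prove that for a prime $\ell \ne \mathop{\rm char} k$ the map
$$
K_n(D; \Z/\ell^{\nu}) \lrto K_n^{\text{\'et}}(D; \Z/\ell^{\nu})
$$
is bijective for $n \ge 3$ and injective for $n=2$. We deduce that
$$
\Nrd : K_2(D) \lrto K_2(F)
$$
is an isomorphism, see Theorem~\ref{main}. For finite $k$ this proves the conjecture from~\cite{Ma} for two-dimensional global fields of characteristic $p$ and degrees prime to $p$. The equality $SK_1(D)=0$ comes out of the same argument. We do not treat degrees divisible by $p$, arithmetic surfaces, or the group $SK_2$ in dimension three.

Kahn and Levine filter the $K$-theory of $D$ by weights. The part of weight $q$ is computed by cycles of codimension $q$ whose multiplicities are divisible by the indices of $D$ at their generic points. Our starting observation is that a Brauer class on a family of points, or on a family of projective curves, is killed by a smooth base change whose fibres have geometrically connected components. We show that Suslin homology with finite coefficients over a finite field satisfies descent for such base changes, see Theorem~\ref{descent}. This is a counterpart of the rigidity theorem of Suslin and V.~Voevodsky~\cite{SV}. It rests on the theorem of M.~Kerz and S.~Saito~\cite{KS}, in the form given by T.~Geisser~\cite{Ge} and by S.~Kelly and Saito~\cite{KeS}.

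Families of points settle the weights $q \ge d$ on a variety of any dimension~$d$, see Theorem~\ref{weights}. On a surface it remains to treat the weight one, where the cycles are families of curves. These curves meet the ramification divisor of $D$, so the observation above does not apply to them directly. We therefore represent a $K$-theory class by matrices congruent to $1$ along the ramification divisor. After suitable blow-ups, the divisors of the reduced norms of these matrices avoid the ramification.

The plan of the paper is the following. In Section~\ref{coverings} we introduce split coverings, and in Section~\ref{sec-descent} we prove the descent theorem. In Section~\ref{models} we describe a Brauer class near a normal crossing divisor. In Section~\ref{sec-weights} we prove Theorem~\ref{weights}. In Section~\ref{tower} we recall the weight filtration and \'etale $K$-theory. In Sections~\ref{relative} and~\ref{matrices} we treat the weight one, see Propositions~\ref{lift} and~\ref{weight-one}. In Section~\ref{sec-main} we prove Theorem~\ref{main}. In Section~\ref{open} we pass from the function field to an open surface.

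\section{Split coverings and Suslin homology}

Throughout the paper, $k$ is a finite or an algebraically closed field, $p$ is its exponential characteristic, and $\ell \ne p$ is a prime. Smooth $k$-schemes are separated and of finite type. For a complex or a spectrum $E$, we denote by $E/\ell$ the cone of multiplication by $\ell$. We write $\Delta^n$ for the algebraic $n$-simplex.

\subsection{Split coverings} \label{coverings}

Following A.N.~Skorobogatov~\cite{Sk}, we call a smooth scheme over a field \emph{split} if it contains a non-empty geometrically connected open subscheme. A smooth morphism $W' \to W$ of smooth $k$-schemes is a \emph{split covering} if its fibres over all scheme points of $W$ are split. Split coverings are stable under base change and under fibre products over $W$.

We call a presheaf with transfers $P$ (see~\cite{MVW}) \emph{negligible} if every section $s \in P(T)$ vanishes on some split covering of $T$. Subobjects, quotients and direct sums of negligible presheaves are negligible.

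If a smooth morphism has a split fibre over a point $t$, then it has split fibres over a dense open subset of the closure of $t$. Hence, by Noetherian induction, it is enough to kill $s$, for each $t \in T$ separately, by a smooth morphism whose fibre over $t$ is split.

For a split covering $W' \to W$ we consider the complex
$$
\check{C}(W'/W) = \bigl( \Ztr(W) \longleftarrow \Ztr(W') \longleftarrow \Ztr(W' \times_W W') \longleftarrow \ldots \bigr) ,
$$
with $\Ztr(W)$ in degree $0$.

\begin{lemma} \label{cech}
\begin{enumerate}
\item The homology presheaves of $\check{C}(W'/W)$ are negligible.
\item The complex $\Hom(\check{C}(W'/W), \Z/\ell)$ is acyclic, where $\Z/\ell$ is the constant presheaf with transfers.
\end{enumerate}
\end{lemma}
\begin{proof}
1. We adapt the argument for \'etale coverings from~\cite[Prop.~6.12]{MVW}. Let $z$ be a cycle of this complex over $T$. Let $Z \subset T \times W$ be the image of its support; it is finite over $T$. Suppose that $T' \to T$ is smooth and that $Z' = Z \times_T T' \to W$ lifts to $W'$. The lift gives an extra degeneracy of the \v{C}ech nerve of $Z' \times_W W' \to Z'$. Direct image along it contracts the complex of finite correspondences supported on this nerve. Thus $z$ becomes a boundary over $T'$.

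We fix $t \in T$ and construct such a $T'$ with split fibre over $t$. Let $O$ be the henselization of $\oo_{t,T}$, and write $Z \times_T \Spec O = \Spec B$. The $O$-algebra $B$ is generated by finitely many integral elements, so it is a quotient of a finite free $O$-algebra $B^+$. We write $B^+ = \prod_a B_a^+$ with local factors, and discard the factors that map to zero in $B$. Since $B^+_a$ is henselian and $W$ is smooth, the morphism $\Spec B \to W$ extends to $\Spec B^+$.

Let $w_a \in W$ be the image of the closed point of $\Spec B_a^+$. We choose an affine open subset $W'_a \subset W'$ whose fibre over $w_a$ is non-empty and geometrically connected. The product of Weil restrictions
$$
\prod_a {\rm Res}_{B_a^+/O} \, (W'_a \times_W \Spec B_a^+)
$$
is smooth over $O$ and carries the required lift. Its geometric fibre over $t$ is an iterated affine bundle over a product of geometric fibres of the schemes $W'_a$ over the points $w_a$. Hence it is non-empty and connected. We obtain $T'$ by spreading this scheme out over a Nisnevich neighbourhood of $t$.

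2. We may assume that $W$ is connected. Let $\Sigma$ be the set of connected components of the geometric generic fibre of $W' \to W$. The components of the $n$-fold fibre power of $W'$ are the orbits of the Galois group of $k(W)$ on $\Sigma^n$. Since the generic fibre is split, $\Sigma$ has a fixed element. Inserting this element is an extra degeneracy on the sets of orbits.
\end{proof}

\begin{lemma} \label{picard}
Let $T$ be a smooth $k$-scheme, $\cC \to T$ a flat projective family of curves, and $\alpha$ the class of an Azumaya algebra on $\cC$. There is a split covering $T' \to T$ such that $\alpha$ vanishes on $\cC \times_T T'$.
\end{lemma}
\begin{proof}
Consider the algebraic stack of $\alpha$-twisted line bundles on $\cC/T$, see~\cite{Li}. It is smooth over $T$, because $H^2(\oo)=0$ on the fibres. Its geometric fibre over $t \in T$ is non-empty, because a projective curve over an algebraically closed field has trivial Brauer group.

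The components of this geometric fibre form a torsor under the group of components of the Picard scheme of $\cC_{\bar t}$. By the degree map, this group is free on the set of irreducible components of $\cC_{\bar t}$. It is therefore a permutation Galois module, and its first cohomology vanishes. So the fibre of the stack over $t$ has a geometrically connected component.

The stack is a union of open substacks, each of which has a $GL_N$-torsor that is an open subscheme of a Quot scheme. Since $GL_N$ is connected, one of these torsors has a split fibre over $t$. After the base change to this torsor there is a twisted line bundle, so $\alpha$ vanishes.
\end{proof}

\subsection{Descent} \label{sec-descent}

For a presheaf with transfers $P$, let $C(P) = P(\Delta^{\bullet})$ be its Suslin complex. Let $\overline{C}(P)$ be the direct limit of the complexes $P(\Delta^{\bullet}_{k'})$ over the finite extensions $k'$ of $k$. We use two known results.

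\begin{itemize}
\item[(A)] If the \'etale sheaf associated with $P$ is zero, then $\overline{C}(P)/\ell$ is acyclic. See~\cite{SV} and~\cite[\S~4]{KeS}.
\item[(B)] Let $k$ be finite, $\varphi$ the Frobenius automorphism, and $Y$ a smooth $k$-scheme. Then the degree map from the complex of coinvariants
$$
\overline{C}(\Ztr(Y))_{\varphi} \otimes \Z/\ell \lrto \Z/\ell \, [\pi_0(Y)]
$$
is a quasi-isomorphism. This is the computation of the Kato--Suslin homology of smooth schemes, see~\cite{Ge}, \cite[\S~3]{KeS} and~\cite{KS}.
\end{itemize}

\begin{Th} \label{descent}
If $P$ is negligible, then the complex $C(P)/\ell$ is acyclic.
\end{Th}
\begin{proof}
A smooth surjection has sections locally in the \'etale topology. Therefore $\overline{C}(P)/\ell$ is acyclic by~(A), and we may assume that $k$ is finite.

We first prove, by induction on $i$, that for every negligible $P$
\begin{equation} \label{ext}
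\Ext^i(P, \Z/\ell) = 0
\end{equation}
in the category of presheaves with transfers. Let $\check{C} = \check{C}(W'/W)$. Its terms are projective. By Lemma~\ref{cech}, the spectral sequence with terms $\Ext^a(H_b \check{C}, \Z/\ell)$ converges to zero. By the same lemma and the induction hypothesis, its terms with $a<i$ vanish. Hence $\Ext^i(H_0 \check{C}, \Z/\ell)=0$. A negligible presheaf $P$ is a quotient of a direct sum of presheaves of the form $H_0\check{C}$, and the kernel is negligible. The long exact sequence now gives~\eqref{ext}.

Choose a resolution $P_{\bullet} \to P$ by direct sums of presheaves $\Ztr(Y)$. The terms of $\overline{C}(\Ztr(Y))$ are permutation modules for $\varphi$, and their invariants form $C(\Ztr(Y))$. Taking total complexes, we obtain an exact sequence of complexes of free abelian groups
$$
0 \lrto C(P_{\bullet}) \lrto \overline{C}(P_{\bullet}) \xrightarrow{\, 1 - \varphi \,} \overline{C}(P_{\bullet}) \lrto \overline{C}(P_{\bullet})_{\varphi} \lrto 0 .
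$$
It remains exact modulo $\ell$. The functors $C$ and $\overline{C}$ are exact, so the two middle complexes are acyclic modulo $\ell$. By~(B), the last complex modulo $\ell$ is quasi-isomorphic to a complex whose dual is $\Hom(P_{\bullet}, \Z/\ell)$. It is acyclic by~\eqref{ext}. Hence $C(P_{\bullet})/\ell \simeq C(P)/\ell$ is acyclic.
\end{proof}

\section{Motivic cohomology twisted by a Brauer class}

We use the motivic stable homotopy category $SH(V)$ and the category of motives $DM(V)$ with coefficients in $\Z[1/p]$, together with their six operations, see~\cite{CD1, CD2}. For an object $\cG$ of either category, $\Gamma(V, \cG)$ is the spectrum of maps from the unit object to $\cG$.

\subsection{Local models along the boundary} \label{models}

Fix an integer $N$ prime to $p$. Let the torus $\Gm^c$ act on $S \times \A^c$ by multiplying each coordinate by the $N$-th power of the corresponding parameter. We call an object $\cG$ on an invariant subscheme \emph{monodromic} if its inverse images under the action and under the projection are isomorphic. By smooth base change, this property is preserved by direct and inverse images along invariant immersions and coordinate projections.

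We denote projections to $S$ by $\pi$, and the zero section by $s$. The next lemma is the contraction argument of T.A.~Springer~\cite{Sp}.

\begin{lemma} \label{contr}
\begin{enumerate}
\item If $\cG$ is monodromic on $S \times \A^c$, then $\pi_* \cG \to s^* \cG$ is an isomorphism.
\item If $\cG$ is monodromic on $S \times \Gm^r$, then $\pi_* \cG \simeq \pi_! \, \cG[r]$.
\end{enumerate}
\end{lemma}
\begin{proof}
1. By the localization triangle we may assume that $s^*\cG=0$. Put $Z = S \times \A^c$. Let $a, {\rm pr} : \A^1 \times Z \to Z$ be the maps $a(\lambda, z) = \lambda^N z$ and ${\rm pr}(\lambda, z)=z$, and let $\Pi = {\rm id} \times \pi$. The object $a^*\cG$ vanishes on $\lambda =0$. Hence the isomorphism over $\lambda \ne 0$ extends to a morphism $a^*\cG \to {\rm pr}^* \cG$. Using also the inverse image under $(\lambda, z) \mapsto (\lambda, \lambda^N z)$, we get
$$
\Pi_* {\rm pr}^* \cG \lrto \Pi_* a^* \cG \lrto \Pi_* {\rm pr}^* \cG .
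$$
This is an endomorphism of the inverse image of $\pi_* \cG$ on $\A^1 \times S$. At $\lambda=1$ it is invertible. At $\lambda =0$ it factors, by naturality of the base change map, through $\pi_* (a^*\cG|_{\lambda =0})=0$. By homotopy invariance the two restrictions coincide. Thus $\pi_*\cG=0$.

2. By induction it is enough to consider $r=1$. Let $j$ be the embedding into $S \times {\mathbb P}^1$. By the first statement, $\pi_*\cG$ maps isomorphically to the restriction of $j_*\cG$ to each of the sections $0$ and $\infty$. The object $\pi_!\,\cG$ is the fibre of the map to the sum of these two restrictions. So it is $\pi_*\cG[-1]$.
\end{proof}

Let $X$ be a smooth $k$-scheme, $R$ a strict normal crossing divisor on it, and $j : U = X \setminus R \to X$ the embedding. Let $\alpha \in \Br(U)$ be killed by $N$.

\begin{lemma} \label{model}
Let $x \in X$ be a point of codimension $c$ which lies on exactly $r$ components of $R$. There are a smooth dense open subset $S$ of the closure of $x$, a class $\alpha_0 \in \Br(S \times \Gm^r)$, and a common Nisnevich neighbourhood of $S \subset X$ and of $S \times 0 \subset S \times \A^c$, with the following properties.
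\begin{enumerate}
\item On this neighbourhood, $R$ is given by $y_1 \cdots y_r=0$, and $\alpha$ is the inverse image of $\alpha_0$.
\item The class $\alpha_0$ is a sum of a class from $S$, of cyclic algebras $(\chi_i, y_i)$, and of multiples of symbol algebras $(y_i, y_{i'})$. Its inverse images under the action of $\Gm^r$ and under the projection are equal.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $k$ is perfect, the henselization $\oo_{x,X}^h$ is isomorphic to the henselization of $k(x)[y_1, \ldots, y_c]$ at the origin, where $y_1, \ldots, y_r$ are equations of the components of $R$. By purity, both groups
$$
H^2(\oo_{x,X}^h[1/y_1 \cdots y_r], \mu_N) \qquad \mbox{and} \qquad H^2({\mathbb G}^r_{m, k(x)}, \mu_N)
$$
are the direct sum, over the subsets $I \subset \{1, \ldots, r\}$, of the groups
$$
H^{2-|I|}\bigl(k(x), \mu_N^{\otimes (1-|I|)}\bigr) \cup \prod_{i \in I} (y_i) .
$$
The Kummer classes $(y_i)$ do not change when $y_i$ is multiplied by an $N$-th power. It remains to spread out.
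\end{proof}

Suppose that objects $\cG_{\alpha}$ are assigned to Brauer classes on smooth schemes, compatibly with smooth inverse images. Then $\cG_{\alpha_0}$ is monodromic. From Lemmas~\ref{contr} and~\ref{model} and homotopy invariance we obtain
\begin{equation} \label{stalk}
(j_* \cG_{\alpha})|_S \simeq \pi_* \cG_{\alpha_0} \simeq \pi_! \, \cG_{\alpha_0} [r] , \qquad \mbox{where} \quad \pi : S \times \Gm^r \to S .
\end{equation}

\subsection{Weights not less than the dimension} \label{sec-weights}

Let $V$ be a smooth $k$-scheme, and let $\alpha$ be the class of an Azumaya algebra on $V$ of degree prime to $p$. For a connected smooth $V$-scheme $W$ we put
$$
\Z_{\alpha}(W) = \ind(\alpha_{k(W)}) \, \Z \subset \Z , \qquad Q_{\alpha} = \Z / \Z_{\alpha} .
$$
On a regular scheme, the index at any point divides the index at the generic point. Under a field extension of degree $e$, the index drops by a factor dividing $e$. Hence $\Z_{\alpha}$ and $Q_{\alpha}$ are presheaves with transfers over $V$, and they define objects of $DM(V)$. For a morphism $f$ of smooth $k$-schemes there is a natural map $f^* Q_{\alpha} \to Q_{f^*\alpha}$, which is an isomorphism when $f$ is smooth. The object $Q_{\alpha}$ is killed by the degree of the algebra.

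For a central simple algebra $D$ over a field, the same definition gives the sheaf $\Z_D$ from~\cite{KL} and the quotient $Q_D$.

\begin{Th} \label{weights}
Let $F$ be a perfect field of transcendence degree $d$ over $k$, and let $D$ be a central simple $F$-algebra of degree prime to $p$. Then the map
$$
H^i(F, \Z_D(q)) \lrto H^i(F, \Z(q))
$$
is an isomorphism for all $q \ge d$ and all $i$.
\end{Th}
\begin{proof}
We have to prove that $H^*(F, Q_D(q))=0$. We proceed in three steps.

First, let $f : V \to \Spec k$ be smooth of pure dimension $e \le q$, with a class $\alpha$ as above. We claim that
\begin{equation} \label{compact}
\Gamma(\Spec k, f_! \, Q_{\alpha}(q)) = 0 .
\end{equation}
Let $Y \to V$ be the Severi--Brauer scheme. It is a split covering, and $Q_{\alpha}$ vanishes on $Y$. By the projection formula, $Q_{\alpha} \simeq Q_{\alpha} \otimes \check{C}(Y/V)$, where the \v{C}ech complex is formed over $V$. The motive $Q_{\alpha}(q-e)$ is effective. So it lies in the localizing subcategory generated by the objects $\check{C}(Y_W/W)$ with $W$ smooth over $V$. We have $f_! = f_{\sharp}(-e)[-2e]$, and $f_{\sharp}$ sends $\check{C}(Y_W/W)$ to the same complex formed over $k$. The sections of this motive over $\Spec k$ are computed by its Suslin complex, see~\cite{MVW}. They vanish modulo $\ell$ by Lemma~\ref{cech} and Theorem~\ref{descent}. Since $\Gamma(\Spec k, -)$ commutes with direct sums, \eqref{compact} holds modulo every $\ell \ne p$. It then holds integrally, because $Q_{\alpha}$ is killed by an integer prime to $p$.

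Second, let $U = X \setminus R$ be as in Section~\ref{models}, with $X$ projective of dimension at most $q$. By Noetherian induction we stratify $X$ by subschemes $S$ from Lemma~\ref{model}. As $X$ is proper, $\Gamma(U, Q_{\alpha}(q)) = \Gamma(X, j_* Q_{\alpha}(q))$ is an iterated extension of the compactly supported sections of $j_*Q_{\alpha}(q)$ over the strata. By~\eqref{stalk}, each of these is a shift of the spectrum~\eqref{compact} for $V = S \times \Gm^r$. We have $\dim V \le \dim X \le q$. Therefore $\Gamma(U, Q_{\alpha}(q))=0$.

Third, let $\xi \in H^i(F, Q_D(q))$. By continuity, $\xi$ comes from a class on a smooth variety $U_0$ with $F_0=k(U_0) \subset F$. By Gabber's theorem~\cite{IT}, there is an alteration $U \to U_0$ of degree prime to $\ell$ such that $U$ is the complement of a strict normal crossing divisor in a smooth projective variety. By the second step, the class vanishes on $U$. Hence its image over the perfect closure of $F_0$ vanishes in a separable extension of degree prime to $\ell$. By the transfer, $\xi$ is killed by an integer prime to $\ell$. This holds for all $\ell \ne p$, so $\xi=0$.
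\end{proof}

\section{$K$-groups of a central simple algebra}

\subsection{Weight filtration and \'etale $K$-theory} \label{tower}

Let $F$ be a perfect field of transcendence degree $d$ over $k$, and let $D$ be as in Theorem~\ref{weights}. Let $K^{(q)}(D, n)$ be the $K$-theory spectrum of $D \otimes F[\Delta^n]$ with supports in closed subsets which meet every face in codimension at least $q$. Let $K^{(q)}(D)$ be the realization of this simplicial spectrum. This is the homotopy coniveau tower of Levine~\cite{Le}. We have $K^{(0)}(D) = K(D)$, and $K^{(q)}(D)$ has no homotopy in degrees less than $q$.

We call a cycle \emph{twisted} if the multiplicity of each component is divisible by the index of $D$ at the generic point of this component. Twisted cycles form a subcomplex $z^q(F, \bullet; D)$ of Bloch's cycle complex. Kahn and Levine~\cite[\S~6]{KL} proved that there are natural equivalences
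\begin{equation} \label{layers}
K^{(q)}(D)/K^{(q+1)}(D) \simeq z^q(F, \bullet; D) \simeq \Gamma(F, \Z_D(q)[2q]) .
\end{equation}
The first one is given by the cycle map on $\pi_0 K^{(q)}(D,n)$. For $q=1$ this map sends the boundary of a generically invertible matrix $g$ to $\dv (\Nrd g)$.

Let $L$ be the Bousfield localization of spectra with respect to complex $K$-theory. It commutes with filtered colimits, see~\cite{Bo}. By Thomason's theorem (see~\cite{Th}, and~\cite{CM} for the general case), the presheaf
$$
\cL : F' \longmapsto L K(D \otimes_F F')/\ell
$$
satisfies \'etale hyperdescent. Its homotopy sheaves are $\mu_{\ell}^{\otimes q}$ in degrees $2q$, $q \in \Z$, and zero in odd degrees. The theorem applies to $D$ because $K(D)$ is a natural direct summand of the $K$-theory of a Severi--Brauer variety~\cite{Q}. Accordingly we put
$$
K_n^{\text{\'et}}(D; \Z/\ell^{\nu}) = \pi_n (LK(D)/\ell^{\nu}) .
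$$

We say that a spectrum $E$ has \emph{level} $c$ if the cone of $E \to LE$ has no homotopy in degrees greater than $c$. Equivalently, $\pi_n E \to \pi_n LE$ is injective for $n =c$ and bijective for $n>c$. This property is preserved by extensions, fibres and filtered colimits. The cone of a map between spectra of level $c$ has level $c+1$.

\begin{prop} \label{high}
\begin{enumerate}
\item The cone of the natural map
$$
K^{(d)}(D)/\ell \lrto R\Gamma_{\text{\rm \'et}}(F, \tau_{\ge 2d} \, \cL)
$$
has homotopy only in degree $d-1$.
\item The spectrum $K(D)/\ell$ has level $-1$ if $d=0$, and level $1$ if $d=1$.
\end{enumerate}
\end{prop}
\begin{proof}
1. Over the algebraic closure of $F$, the $q$-th layer~\eqref{layers} modulo $\ell$ is $\mu_{\ell}^{\otimes q}[2q]$. So the \'etale sheaf associated with $K^{(q)}(D)/\ell$ is $\tau_{\ge 2q}\, \cL$. Both towers converge. By Theorem~\ref{weights}, the map on the layers with $q \ge d$ is
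$$
H^i(F, \Z/\ell(q)) \lrto H^i_{\text{\'et}}(F, \mu_{\ell}^{\otimes q}) .
$$
By the Rost--Voevodsky theorem~\cite{V} it is bijective for $i \le q$. Its source vanishes for $i>q$, and its target vanishes for $i > d+1$. Thus the only contribution to the cone has $q=d$ and $i=d+1$. It lies in degree $2q-i = d-1$.

2. The case $d=0$ is immediate from the first statement. For $d=1$ we note in addition that the layer of weight $0$ is $\Z/\ell$ in degree $0$, and that $R\Gamma_{\text{\'et}}(F, \tau_{\le 0} \, \cL)$ has no homotopy in positive degrees.
\end{proof}

By the transfer, a purely inseparable extension of the centre does not change $K(D)[1/p]$. So the second statement holds for imperfect fields as well.

\subsection{Lifting to relative $K$-theory} \label{relative}

From now on, $F$ is the function field of a surface over $k$, and $D$ is a central simple $F$-algebra of degree prime to $p$. Enlarging $k$, we assume that it is algebraically closed in $F$. The tower $K^{(q)}(D)$, the cycle complexes and the motivic cohomology are always taken over the perfect closure of $F$.

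Let $X$ be a smooth projective model of $F$. Let $R \subset X$ be a non-empty strict normal crossing divisor with ideal sheaf $I$, such that $D$ extends to an Azumaya algebra $\cA$ on $U = X \setminus R$. Denote the class of $\cA$ by $\alpha$. We extend $\cA$ to an arbitrary coherent $\oo_X$-order $\Lambda \subset D$. Let $K(X; \Lambda, I)$ be the fibre of the map of non-connective spectra $K(X; \Lambda) \to K(X; \Lambda/I\Lambda)$.

\begin{prop} \label{lift}
Let $n \ge 2$, and let $\xi \in K_n(D; \Z/\ell)$ have zero image in \'etale $K$-theory. Then, for suitable $X$, $R$ and $\Lambda$, the element $\xi$ comes from $\pi_n (K(X; \Lambda, I)/\ell)$.
\end{prop}
\begin{proof}
Since $K$ and $L$ commute with filtered colimits, we can choose $X$, $R$ and $\cA$ so that $\xi$ comes from an element $\xi_U$ of $\pi_n(K(U; \cA)/\ell)$ which vanishes after applying $L$.

For a coherent sheaf of algebras, its $K$-theory modulo $\ell$ on smooth schemes over the base satisfies Nisnevich descent and the projective bundle formula. It is also homotopy invariant, because $\ell$ is invertible~\cite{We}. So it is represented by a motivic spectrum. We obtain $\cK_{\alpha} \in SH(U)$ from $\cA$, and $\cK' \in SH(X)$ from the relative theory of $(\Lambda, I\Lambda)$. We have $j^* \cK' = \cK_{\alpha}$, which gives a map $j_! \, \cK_{\alpha} \to \cK'$. Put $\cN = (j_* \cK_{\alpha})|_R$. There is a fibre sequence
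$$
\Gamma(X, j_! \, \cK_{\alpha}) \lrto K(U; \cA)/\ell \lrto \Gamma(R, \cN) .
$$
It is enough to prove that $\Gamma(R, \cN)$ has level $2$. Indeed, then the image of $\xi_U$ in $\pi_n \Gamma(R, \cN)$ is zero.

We first consider tori. Let $x \in R$, and let $\alpha_0$ be the class on ${\mathbb G}_{m,k(x)}^r$ from Lemma~\ref{model}. It is represented by a tensor product of a constant algebra, cyclic algebras and symbol algebras. This is a ${\mathbb Q}^r$-graded Azumaya algebra over $k(x)[y_1^{\pm 1}, \ldots, y_r^{\pm 1}]$. By the graded Wedderburn theorem (see~\cite{HW}), it is Morita equivalent to a graded division algebra. The group of degrees of the latter is a lattice of rank $r$. Hence this algebra is obtained from its part $D_0$ of degree zero by $r$ skew Laurent extensions. Here $D_0$ is a division algebra whose dimension over $k(x)$ is finite and prime to $p$.

For a regular Noetherian ring $B$ with an automorphism $\sigma$, the spectrum $K(B[t^{\pm 1}; \sigma])$ is the cone of an endomorphism of $K(B)$, see~\cite{Gr}. Applying Proposition~\ref{high} to $D_0$, we obtain
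\begin{equation} \label{torus}
K({\mathbb G}^r_{m, k(x)}; \alpha_0)/\ell \quad \mbox{has level} \quad
\begin{cases}
1, & \mbox{if $x$ is closed and $r \le 2$,} \\
2, & \mbox{if $x$ is generic in $R$ and $r=1$.}
\end{cases}
\end{equation}

Now consider the localization sequence
$$
\bigoplus_{x \; {\rm closed}} \Gamma_x(R, \cN) \lrto \Gamma(R, \cN) \lrto \bigoplus_{\eta \; {\rm generic}} \Gamma(\eta, \cN) .
$$
The last term has level $2$ by~\eqref{stalk} and~\eqref{torus}. The spectrum $\Gamma_x(R, \cN)$ depends only on a Nisnevich neighbourhood of $x$. By Lemma~\ref{model} we may compute it for the divisor $R_0 = \{ y_1 \cdots y_r =0 \}$ in $\A^2_{k(x)}$. There it is the fibre of the map
$$
\Gamma(R_0, \cN) \lrto \Gamma(R_0 \setminus 0, \cN) .
$$
By Lemma~\ref{contr}, the source is the spectrum of sections of $\cN$ restricted to the origin, that is, $K({\mathbb G}^r_{m,k(x)}; \alpha_0)/\ell$. By the same lemma in the normal direction, each of the $r$ components of $R_0 \setminus 0$ contributes $K({\mathbb G}^2_{m,k(x)}; \alpha_0)/\ell$ to the target. Both have level $1$ by~\eqref{torus}. Therefore $\Gamma(R, \cN)$ has level $2$.
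\end{proof}

\subsection{Divisors of matrices congruent to $1$} \label{matrices}

We keep $X$, $R$ and $\Lambda$ as in Section~\ref{relative}. We call a closed point $x \in R$ \emph{good} if $R$ is smooth at $x$ and $\alpha$ vanishes over $\Frac \oo^h_{x,X}$.

\begin{lemma} \label{ample}
There is an effective ample divisor $H$ on $X$ which meets $R$ only in finitely many good points.
\end{lemma}
\begin{proof}
Let $x$ be a smooth closed point of $R$. Since $\Br (k(x))=0$, the formula in the proof of Lemma~\ref{model} shows that $x$ is good if it splits completely in the cyclic covering given by the residue of $\alpha$. If $k$ is algebraically closed, this always holds, and a general hyperplane section works.

Let $k$ be finite. By the Chebotarev theorem, each component $R_i$ contains a good point $x_i$. Take an ample line bundle $M$ and positive integers $d_i$ such that $\deg (M|_{R_i}) = d_i \deg x_i$. The bundle $M|_R \otimes \oo_R(-\sum d_i x_i)$ has degree zero on all geometric components of $R$, so it has finite order. After multiplying $M$ and the $d_i$ by a large common factor, this bundle is trivial and $H^0(X, M) \to H^0(R, M|_R)$ is surjective. We lift a section with divisor $\sum d_i x_i$.
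\end{proof}

The surface $X \setminus H$ is affine. We put
$$
A = (1+I)^{-1} \oo(X \setminus H) , \qquad A_n = \bigl(1 + I A[\Delta^n]\bigr)^{-1} A[\Delta^n] , \qquad \Lambda_n = \Lambda \otimes A_n .
$$
The rings $\Lambda_n$ form a simplicial ring, and $I\Lambda_n$ lies in the Jacobson radical of $\Lambda_n$. Let $GL(I\Lambda_n)$ be the group of stable matrices congruent to $1$ modulo $I\Lambda_n$. The reduced norm of such a matrix is regular and invertible at the vertices of $\Delta^n_F$. So we have a simplicial subgroup
$$
Z_n = \{ \dv (\Nrd g) \, : \, g \in GL(I\Lambda_n) \} \subset z^1(F, n; D) .
$$

\begin{lemma} \label{key}
The map $H_n(Z_{\bullet}/\ell) \to H_n(z^1(F, \bullet; D)/\ell)$ is zero for $n \ge 2$.
\end{lemma}
\begin{proof}
Clearing denominators, we see that $Z_e$ is generated by the divisors of the polynomials
\begin{equation} \label{polys}
h = \Nrd g \in 1 + IA[\Delta^e] ,
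\end{equation}
where $g$ is a matrix over $\Lambda \otimes A[\Delta^e]$ congruent to $1$ modulo $I$. A homology class involves only finitely many of them. So it is enough to place the divisors of finitely many polynomials~\eqref{polys} in a subcomplex of $z^1(F, \bullet; D)$ whose homology modulo $\ell$ vanishes in degrees at least $2$.

Let $c_1, \ldots, c_s \in IA$ be the coefficients of the polynomials $h-1$. The rational map $(1 : c_1 : \ldots : c_s)$ is regular along $R \setminus H$. We resolve it by blow-ups $X' \to X$. Their centres lie over points of $U$ and over good points, so $\alpha$ is unramified along all exceptional curves. Let $R'$ be the strict transform of $R$. By purity,
$$
\alpha \in \Br(X' \setminus R') .
$$
The morphism $X' \to {\mathbb P}^s$ sends $R'$ to the point $(1:0: \ldots : 0)$. Hence the inverse image $P$ of the hyperplane at infinity is disjoint from $R'$. The class $\alpha$ vanishes at the generic points of $P$, because a smooth projective curve over $k$ has trivial Brauer group. Let ${\mathfrak a} \subset \oo(X' \setminus P)$ be the ideal of functions that vanish on $R'$. It contains $c_1, \ldots, c_s$.

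For a connected smooth $k$-scheme $T$, let $G(T) \subset k(X \times T)^*$ be the group generated by the multiplicative monoid $1 + {\mathfrak a} \otimes_k \oo(T)$. Let $T_1 \to T$ be finite and surjective, with $T_1$ integral. The norm of $1 + \sum a_i f_i$, where $a_i \in {\mathfrak a}$ and $f_i \in \oo(T_1)$, is a polynomial in the $a_i$ over $\oo(T)$ with constant term $1$. Thus norms make $G$ a presheaf with transfers.

The complex $C(G)$ is acyclic. Indeed, the simplicial monoid $1 + {\mathfrak a} \otimes k[\Delta^{\bullet}]$ is contractible, since ${\mathfrak a} \otimes k[\Delta^{\bullet}]$ is a module over the contractible simplicial ring $k[\Delta^{\bullet}]$. A commutative cancellative monoid and its group completion have equivalent classifying spaces. So the classifying space of $G(\Delta^{\bullet})$ is contractible too.

An element $h \in G(T)$ has a value $h_t$ at every scheme point $t \in T$. It is a non-zero rational function on $X'_{k(t)}$, and its divisor avoids $R'$. Let $G_D(T) \subset G(T)$ consist of those $h$ for which all the divisors $\dv(h_t)$ are twisted with respect to $\alpha$. Twisted divisors are preserved by extensions of the ground field and by direct images along finite extensions. Hence $G_D$ is a subpresheaf with transfers. It contains our polynomials~\eqref{polys}, because their values are reduced norms, and the divisor of a reduced norm is twisted wherever $\alpha$ is unramified.

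We claim that $G/G_D$ is negligible. Let $h \in 1 + {\mathfrak a} \otimes \oo(T)$. It is a section of $\oo(bP)$ on $X' \times T$ for some $b$, and this section vanishes nowhere on $R' \times T$. Its zero scheme is therefore a flat projective family of curves over $T$, contained in $(X' \setminus R') \times T$. By Lemma~\ref{picard}, $\alpha$ vanishes on this family after a split covering $T' \to T$. The poles of $h$ lie on $P$. Hence $h|_{T'} \in G_D(T')$, which proves the claim.

By Theorem~\ref{descent}, the complex $C(G_D)/\ell \simeq C(G)/\ell$ is acyclic. Let $h \in G_D(\Delta^e)$. It is regular and invertible at the generic point of every fibre of $X' \times \Delta^e \to \Delta^e$. So its divisor on $\Delta^e_F$ avoids the vertices, and all components of this divisor dominate $\Delta^e$. The condition at the generic point of $\Delta^e$ then shows that the divisor is twisted. Thus we have a map of complexes
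$$
\dv : C(G_D) \lrto z^1(F, \bullet; D) .
$$
Its kernel is the constant simplicial group $G_D(\Spec k)$. This group is torsion-free, since a root of unity that equals $1$ on $R'$ is $1$. Therefore the homology modulo $\ell$ of the image of $\dv$ vanishes in degrees at least $2$. This image is the required subcomplex.
\end{proof}

\begin{prop} \label{weight-one}
For $n \ge 2$, the image of $\pi_n(K(X; \Lambda, I)/\ell)$ in $K_n(D; \Z/\ell)$ is contained in the image of $\pi_n(K^{(2)}(D)/\ell)$.
\end{prop}
\begin{proof}
Let $E_e$ be the fibre of the map $\tau_{\ge 1} K(\Lambda_e) \to \tau_{\ge 1} K(\Lambda_e/I\Lambda_e)$. Since the ideal lies in the radical, $GL(\Lambda_e) \to GL(\Lambda_e/I\Lambda_e)$ is surjective. So $E_e$ is the cover $\tau_{\ge 1}$ of the relative $K$-theory spectrum. As $n \ge 2$, an element of $\pi_n(K(X; \Lambda, I)/\ell)$ restricts to an element of $\pi_n(E_0/\ell)$.

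The realization of $E_{\bullet}$ is contractible. Indeed, as a simplicial set, $GL(I\Lambda_{\bullet})$ is the set of finite matrices over $I\Lambda_{\bullet}$. This is a module over $k[\Delta^{\bullet}]$, so it is contractible. Hence $BGL(\Lambda_{\bullet}) \to BGL(\Lambda_{\bullet}/I\Lambda_{\bullet})$ is an equivalence on realizations. After the plus construction in each degree it becomes a homology equivalence of connected $H$-spaces, and so again an equivalence.

Let $\Phi_e$ be the fibre of the map $E_0 \to E_e$. It is a connective spectrum, and by the above $|\Phi_{\bullet}| \simeq E_0$. Let $O_e$ be the semilocal ring of the vertices of $\Delta^e$ over the perfect closure of $F$. Then $K^{(1)}(D,e)$ is the fibre of the map from $K^{(0)}(D,e)$ to $K(D \otimes O_e)$. Since $A_e \subset O_e$, we get a map of simplicial spectra
$$
\Phi_{\bullet} \lrto K^{(1)}(D, \bullet) .
$$
Its realization lifts the map $E_0 \to K^{(0)}(D)$ to $K^{(1)}(D)$.

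The composite of this map with the cycle map to $z^1(F, \bullet; D)$ factors through $\pi_0 \Phi_{\bullet}$. The group $\pi_0 \Phi_e$ is a quotient of $\pi_1 E_e$, and the latter is generated by $GL(I\Lambda_e)$. So the composite factors through $Z_{\bullet}$. By Lemma~\ref{key} it is zero on $\pi_n$ modulo $\ell$. The statement now follows from~\eqref{layers}.
\end{proof}

\subsection{Comparison theorem and the reduced norm} \label{sec-main}

\begin{Th} \label{main}
Let $F$ be the function field of a surface over a finite or an algebraically closed field of exponential characteristic $p$. Let $D$ be a central simple $F$-algebra of degree prime to $p$.
\begin{enumerate}
\item For every prime $\ell \ne p$ and every $\nu \ge 1$, the map
$$
K_n(D; \Z/\ell^{\nu}) \lrto K_n^{\text{\rm \'et}}(D; \Z/\ell^{\nu})
$$
is bijective for $n \ge 3$ and injective for $n=2$.
\item We have $H^i(F, \Z_D(1))=0$ for $i \le 0$, and the map from $H^1(F, \Z_D(1))$ to $H^1(F, \Z(1))$ is injective.
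\item The reduced norm $K_2(D) \to K_2(F)$ is an isomorphism, and $SK_1(D)=0$.
\end{enumerate}
\end{Th}
\begin{proof}
1. We have to show that $K(D)/\ell^{\nu}$ has level $2$, and it is enough to take $\nu=1$. By Proposition~\ref{high}, the map
\begin{equation} \label{two}
\pi_n (K^{(2)}(D)/\ell) \lrto \pi_n R\Gamma_{\text{\'et}}(F, \tau_{\ge 4}\, \cL)
\end{equation}
is bijective for $n \ge 2$ and injective for $n=1$. The spectrum $R\Gamma_{\text{\'et}}(F, \tau_{\le 2} \, \cL)$ has no homotopy above degree $2$. Hence the map from $\pi_n(K^{(2)}(D)/\ell)$ to $K_n^{\text{\'et}}(D; \Z/\ell)$ is injective for $n=2$ and bijective for $n \ge 3$. This gives the surjectivity.

Now let $n \ge 2$, and let $\xi \in K_n(D; \Z/\ell)$ vanish in \'etale $K$-theory. By Propositions~\ref{lift} and~\ref{weight-one}, $\xi$ comes from $\pi_n(K^{(2)}(D)/\ell)$. This group injects into \'etale $K$-theory, so $\xi=0$.

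2. Let $n \ge 2$, and let $z \in H^{2-n}(F, \Z_D(1)/\ell)$ have zero image in $H^{2-n}_{\text{\'et}}(F, \mu_{\ell})$. We show that $z=0$. The boundary of $z$ in $\pi_{n-1}(K^{(2)}(D)/\ell)$ vanishes by the injectivity of~\eqref{two}. So $z$ lifts to $\tilde{z} \in \pi_n(K^{(1)}(D)/\ell)$. By the surjectivity of~\eqref{two}, we can choose $\tilde{z}$ with zero image in $\pi_n R\Gamma_{\text{\'et}}(F, \tau_{\ge 2}\,\cL)$. By the first statement, $\tilde{z}$ vanishes in $K_n(D; \Z/\ell)$. The layer of weight $0$ is concentrated in degree $0$, so $\tilde{z}=0$, and $z=0$.

It follows that $H^i(F, \Z_D(1)/\ell)$ vanishes for $i<0$ and injects into $H^0(F, \Z/\ell(1))$ for $i=0$. Therefore $H^i(F, Q_D(1)/\ell)=0$ for $i \le -1$. Hence $H^i(F, Q_D(1))$ has no $\ell$-torsion for $i \le 0$, for every $\ell \ne p$. These groups are killed by the degree of $D$, so they vanish. The statement follows from the triangle $\Z_D(1) \to \Z(1) \to Q_D(1)$.

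3. By the transfer from a splitting field, the kernels and cokernels of the reduced norms are killed by the degree of $D$. So we may invert $p$ and replace $F$ by its perfect closure. By the second statement, the spectral sequence of the tower~\eqref{layers} shows that the edge maps
$$
\epsilon : H^j(F, \Z_D(j)) \lrto K_j(D) , \qquad j=1,2 ,
$$
are isomorphisms.

The composite $\Nrd \circ \, \epsilon$ is, up to sign, the map induced by $\Z_D \subset \Z$. Indeed, both maps are natural in the field, and they agree up to sign over the function field $F'$ of the Severi--Brauer variety of $D$, where $D$ splits. Moreover, $K_j(F) \to K_j(F')$ is injective; for $j=2$ this is Suslin's theorem~\cite{S1}, since $F$ is algebraically closed in $F'$. The map induced by $\Z_D \subset \Z$ is injective for $j=1$ by the second statement. It is bijective for $j=2$ by Theorem~\ref{weights}.
\end{proof}

\begin{nt} {\em
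By the third statement, the group $SL(D)$ of stable matrices with reduced norm $1$ is perfect, and the kernel of its universal central extension is $K_2(F)$. So the central extensions of $SL(D)$ by an abelian group correspond bijectively to those of $SL(F)$. In particular, the extensions by $\Z$ given by the symbols of~\cite{Pa, O} have canonical counterparts for $D$, also at the pairs $x \in C$ where $D$ is ramified.
}
\end{nt}

\section{Case of an open surface} \label{open}

For a smooth variety $Y$ over a finite field, the Rost--Voevodsky theorem compares algebraic and \'etale $K$-theory in a range of degrees which starts near $\dim Y$. For Severi--Brauer schemes over surfaces, Theorem~\ref{main} gives a range which does not depend on the dimension.

\begin{prop} \label{sb}
Let $U$ be a smooth surface over $k$. Let $\cA$ be an Azumaya algebra on $U$ of degree prime to $p$, and let $Y \to U$ be its Severi--Brauer scheme. Then the spectra $K(U; \cA)/\ell^{\nu}$ and $K(Y)/\ell^{\nu}$ have level $2$. In particular, the groups $K_n(Y; \Z/\ell^{\nu})$ are finite for all $n \ge 2$.
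\end{prop}
\begin{proof}
By localization and d\'evissage~\cite{Q}, $K(U; \cA)$ is an iterated extension of direct sums of the spectra $K(\cA \otimes k(x))$, where $x$ runs over the scheme points of $U$. Modulo $\ell^{\nu}$, these spectra have level $2$ by Proposition~\ref{high} and Theorem~\ref{main}. By~\cite{Q}, the spectrum $K(Y)$ is a finite direct sum of spectra $K(U; \cA^{\otimes i})$. The \'etale $K$-groups of $Y$ with finite coefficients are finite, by the descent spectral sequence and the finiteness of \'etale cohomology over $k$.
\end{proof}

\end{document}
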